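\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\mot}{\mathfrak{m}}
\newcommand{\lp}{\circlearrowleft}
\newcommand{\Cbar}{\overline{C}}
\newcommand{\Assoc}{\mathrm{Assoc}}
\newcommand{\GRT}{\mathrm{GRT}}
\newcommand{\KZ}{\mathrm{KZ}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\OC}{\mathsf{OC}}
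\newcommand{\Ger}{\mathsf{Ger}}
\newcommand{\Arn}{\mathsf{Arn}}
\newcommand{\Gra}{\mathsf{Gra}}
\newcommand{\KGra}{\mathsf{KGra}}
\newcommand{\Graphs}{\mathsf{Graphs}}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\PaB}{\mathsf{PaB}}
\newcommand{\PaCD}{\mathsf{PaCD}}

\begin{document}

\title{Kontsevich weights, associators and the motivic Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Kontsevich's formula for deformation quantization makes sense for every Drinfeld associator. To each Kontsevich graph we attach a canonical polynomial function on the scheme of associators, defined over $\QQ$ and depending only on the integrand. These functions are the weights of a formality morphism. Their values at the Knizhnik--Zamolodchikov associator are Kontsevich's integrals, for both the harmonic and the logarithmic propagator. For the latter, we obtain an equivariant bijection from associators to homotopy classes of stable formality morphisms. It follows that the motivic Galois group acts on Kontsevich's formula itself, graph by graph, and that the weight drop of Banks--Panzer--Pym holds motivically.
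\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $\Gamma$ be a directed graph without loops, with $n\ge1$ \emph{aerial} and $m$ \emph{ground} vertices. Suppose it has $2n+m-2$ edges, all starting at aerial vertices. Place the aerial vertices in the upper half-plane and the ground vertices on the real line. To an edge $i\to j$, attach the form
\begin{equation}\label{eq:prop}
\omega^t_{ij}=\frac{t}{2\pi\iu}\,\dd\log\frac{z_i-z_j}{\bar z_i-z_j}+\frac{1-t}{2\pi\iu}\,\dd\log\frac{z_i-\bar z_j}{\bar z_i-\bar z_j}.
\end{equation}
The \emph{weight} of $\Gamma$ is the integral
\[
I_\Gamma(t)=\int_{\Cbar_{n,m}}\omega^t_\Gamma,\qquad \omega^t_\Gamma=\bigwedge_{i\to j}\omega^t_{ij},
\]
over the space of such configurations. These integrals converge and satisfy an infinite system of quadratic relations, which say that they are the coefficients of a formality morphism. In particular they quantize every Poisson structure on affine space. The case $t=\frac12$ is Kontsevich's original formula \cite{K03}. The logarithmic case $t=1$ was proposed in \cite{K99}, and it was established in \cite{ARTW} together with the interpolating family.

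Banks, Panzer and Pym \cite{BPP} proved that the weights are linear combinations of normalized multiple zeta values $\zeta(\mathbf s)/(2\pi\iu)^{|\mathbf s|}$. They also found a \emph{weight drop}. Although the integral has dimension $2n+m-2$, only values with $|\mathbf s|\le q(n,m)$ occur, where
\[
q(n,m)=\begin{cases}n+m-2&m\ge1,\\ n-1&m=0.\end{cases}
\]

Kontsevich \cite{K99} predicted that the motivic Galois group acts on deformation quantization through these periods. For instance, replacing $\zeta(3)$ by $\zeta(3)+c$ throughout the formula, with the corresponding changes to the other multiple zeta values, should produce another formality morphism. Unless one assumes the period conjecture, the numerical results do not even give a meaning to this substitution. One needs canonical motivic lifts of the weights, and one needs the quadratic relations to hold between the lifts. An action of the Grothendieck--Teichm\"uller group on \emph{homotopy classes} of formality morphisms is known \cite{Dol,Wil}, but it says nothing about an individual weight.

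Dupont, Panzer and Pym \cite{DPP} built their theory of regularized integration with this problem in view, and announced the Galois action and a geometric explanation of the weight drop as goals for future work. In this paper we obtain both, in a stronger form where the motivic Galois group is replaced by the Grothendieck--Teichm\"uller group.

\subsection{Approach and results}
Let $\Assoc$ be the affine $\QQ$-scheme of Drinfeld associators, normalized so that the braiding is $\exp(t_{12}/2)$. It is a torsor under the prounipotent group $\GRT_1$, it has rational points, and it has a distinguished complex point $\Phi_\KZ$ \cite{Dr}. We say that a function on $\Assoc$ has \emph{degree at most $j$} if it is a linear combination of products of coefficients of $\Phi$ whose word lengths add up to at most $j$.

\begin{theorem}\label{thm:main}
To every graph $\Gamma$ as above there is canonically attached an element $W_\Gamma\in\mathcal O(\Assoc)[t]$, with the following properties.
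\begin{enumerate}
\item For every $\QQ$-algebra $R$, every $\Phi\in\Assoc(R)$ and every $t\in R$, the elements $W_\Gamma(\Phi,t)$ are the weights of a stable formality morphism $U^{\Phi,t}$.
\item $W_\Gamma(\Phi_\KZ,t)=I_\Gamma(t)$.
\item Every linear relation between the integrands $\omega^t_\Gamma$ is satisfied by the $W_\Gamma$.
\item $W_\Gamma$ has degree at most $q(n,m)$.
\end{enumerate}
\end{theorem}

For the logarithmic propagator, this family gives a distinguished representative of every homotopy class.

\begin{theorem}\label{thm:torsor}
Over any field of characteristic zero, the map $\Phi\mapsto U^{\Phi,1}$ induces a bijection from associators to homotopy classes of stable formality morphisms. It intertwines the action of $\GRT_1$ with that of the graph complex, via Willwacher's isomorphism.
\end{theorem}

Let $\LL$ be the motivic version of $2\pi\iu$. Evaluating $W_\Gamma$ on the motivic associator gives a motivic period $W^\mot_\Gamma$.

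\begin{corollary}\label{cor:motivic}
The following statements hold.
\begin{enumerate}
\item $W^\mot_\Gamma$ has period $I_\Gamma(t)$. It is a $\QQ[t]$-linear combination of elements $\zeta^\mot(\mathbf s)/\LL^{|\mathbf s|}$ with $|\mathbf s|\le q(n,m)$.
\item The $W^\mot_\Gamma$ satisfy the formality relations. Thus every Galois conjugate of Kontsevich's formula is a formality morphism.
\item For $t=1$, distinct Galois conjugates are never homotopic.
\end{enumerate}
\end{corollary}

A proof of the Deligne--Drinfeld conjecture has recently appeared as a preprint \cite{OAI}. Granting it, part (3) improves to the statement that \emph{every stable formality morphism is homotopic to exactly one Galois conjugate of the logarithmic formula}. We use \cite{OAI} nowhere else.

\subsubsection{The method of images}
Reflection in the real line turns a configuration of $n$ aerial and $m$ ground points into a configuration of $2n+m$ points in the plane. This operation respects the operad structures. An associator identifies chains on the little disks operad with the Gerstenhaber operad, so it turns the fundamental class of $\Cbar_{n,m}$ into a Gerstenhaber word in $2n+m$ letters. We define $W_\Gamma$ by pairing this word with $\omega^t_\Gamma$. The word depends on choices, but the pairing does not. For $t=1$ this gives a short proof of the formality theorem that starts from an associator and evaluates no integrals.

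\subsubsection{Regularized integrals}
To recover Kontsevich's numbers we must integrate \emph{all} logarithmic forms in the $2n+m$ points, compatibly with the boundary. Most of these integrals diverge. They are handled by the Stokes and Fubini formulae of \cite{DPP}, applied to a degenerate regularization.

\subsubsection{The weight drop}
The fundamental class lives in the homology of a complex of trees, which is a graded representation of $\GRT_1$. The trees that record an aerial point meeting its own image cancel in homology. This removes the $n$ lowest weights from the representation, or $n-1$ of them when $m=0$.

\subsection{Relation to other work}
Tamarkin \cite{T98,T03} first derived the formality theorem from an associator. His morphism is produced by obstruction theory and is defined up to homotopy; its equivariance is proved in \cite{DP}. Rossi and Willwacher \cite{RW} determined the associators that correspond to the homotopy classes of the family \eqref{eq:prop}. Our contribution is to work with the weights themselves.

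Theorem~\ref{thm:main} gives a new proof of the main theorem of \cite{BPP} with rational coefficients. That paper also controls denominators, which we do not. Ritland \cite{Ri} showed that the logarithmic weights span all normalized multiple zeta values; see also \cite{Ba}.

Doubling the points is implicit in \eqref{eq:prop} and is used in \cite{BPP}. Alm \cite{Alm} studied the operations given by integrals over real configurations, which is the case with no aerial points, and Idrissi \cite{Id} used associators to model the Swiss-cheese operad. The logarithmic approach to the little disks operad is developed in \cite{DPP2}. The proof of Proposition~\ref{prop:vanishing} is an algebraic version of Kontsevich's logarithm trick \cite{K03}.

We work on affine space throughout, and do not examine the conditions needed to globalize $U^{\Phi,t}$ to manifolds.

\subsection*{Conventions and notation}
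We write $N=2n+m$ and $d=N-2$. Edges of graphs are ordered up to even permutation. Signs follow the Koszul rule, with orientations as in \cite{K03}. Complexes built from chord diagrams or from graphs with internal vertices are completed with respect to their weight grading, as are their tensor products.

\section{Operads, graphs and associators}

\subsection{Configuration spaces}
Let $F(k)$ be the Fulton--MacPherson compactification of the space of $k$ points in $\CC$, modulo translations and dilations. Let $\Cbar_{n,m}$ be Kontsevich's compactification, which has dimension $d$. The spaces $F(k)$ (the \emph{closed} colour) and $\Cbar_{n,m}$ (the \emph{open} colour) form a two-coloured operad whose compositions are the inclusions of faces. The fundamental classes of the faces span a dg operad $\OC$. As a graded operad it is free on the classes $[F(k)]$ and $[\Cbar_{n,m}]$, the latter taken for each ordering of the ground points.

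For a two-coloured dg operad $Q$, morphisms $\OC\to Q$ are the Maurer--Cartan elements of a convolution dg Lie algebra $\fg(Q)$; see \cite{Dol}. Its bracket is a sum of operadic compositions. Give $[F(k)]$ the grade $2k-2$ and $[\Cbar_{n,m}]$ the grade $N-1$. These grades are positive and add under composition, so the gauge group is prounipotent. We write $[\OC,Q]$ for the set of gauge classes, and $\dd_w$ for the differential twisted by a Maurer--Cartan element $w$. By the Goldman--Millson theorem, a quasi-isomorphism $Q\to Q'$ induces a bijection $[\OC,Q]\to[\OC,Q']$, with coefficients in any $\QQ$-algebra.

\subsection{Graphs}
We describe operads of graphs through their dual cooperads.

The dual of $\Gra(k)$ is the exterior algebra on symbols $e_{ab}=e_{ba}$ with $a\ne b$. When a subset $S$ is collapsed, $e_{ab}$ goes to the inner factor if $a,b\in S$, and to the corresponding edge of the outer factor otherwise. Imposing the Arnold relations gives the algebra $\Arn(k)$, whose generators we call $\alpha_{ab}$. It embeds in the holomorphic forms on configuration space by $\alpha_{ab}\mapsto\dd\log(z_a-z_b)/2\pi\iu$, and it vanishes in degrees above $k-1$. Its dual is the Gerstenhaber operad $\Ger\subset\Gra$.

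The dual of the two-coloured operad $\KGra^\lp$ is the exterior algebra on symbols $(i\to j)$, where $i$ is aerial and $j$ is any vertex. Loops $(i\to i)$ are allowed, and in the closed colour all vertices are aerial. There are two kinds of cocomposition.
\begin{itemize}
\item If $S$ collapses to an aerial vertex $*$, an edge inside $S$ goes to its inner copy plus the outer loop $(*\to*)$.
\item If $S$ collapses to a ground vertex, an edge inside $S$ goes to its inner copy, and an edge leaving $S$ goes to zero.
\end{itemize}
In both cases the remaining edges go to their images in the outer factor. Graphs without loops span a suboperad $\KGra\subset\KGra^\lp$, which acts on polyvector fields and functions.

A \emph{stable formality morphism} \cite{Dol} is a morphism $U\colon\OC\to\KGra$ satisfying three normalizations:
\begin{itemize}
\item its closed part is the Schouten bracket;
\item its part with $n=0$ is the commutative product;
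\item the corolla with one aerial vertex and $m$ edges has weight $1/m!$.
\end{itemize}
The weight of $\Gamma$ in $U$ is $\langle\Gamma,U[\Cbar_{n,m}]\rangle$. A \emph{homotopy} is a gauge transformation supported on the open components with $n\ge1$.

Let $\tau$ be the projection that discards graphs with loops.

\begin{lemma}\label{lem:loops}
Let $U^\lp\colon\OC\to\KGra^\lp$ be a morphism whose closed part is the Schouten bracket. Then $U=\tau U^\lp$ is a morphism $\OC\to\KGra$, and $\tau\dd_{U^\lp}=\dd_U\tau$ on open components.
\end{lemma}

\begin{proof}
Insertion at a ground vertex never removes a loop. Inserting the bracket at a vertex with a loop can turn the loop into an edge between the two new vertices. Such terms contain the square of the odd element $(1\to2)+(2\to1)$, so they vanish.
\end{proof}

\subsection{Associators}
Let $\ft(k)$ be the Drinfeld--Kohno Lie algebra, with generators $t_{ab}$ of weight one. Let $\PaB$ be the full suboperad of the fundamental groupoid $\Pi F$ whose objects are the parenthesized permutations, viewed as corners of $F(k)$. An associator over $R$ is the same as an operad morphism $\PaB\to\exp(\ft\otimes R)$ that sends the half twist to $\exp(t_{12}/2)$. Keeping the objects, it is a morphism to the operad $\PaCD$ of parenthesized chord diagrams, on which $\GRT_1$ acts \cite{Dr,Fr}.

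Write $\Ch$ for normalized chains, $\mathrm{Bar}(\ft)$ for the bar complex of the enveloping algebra, and $\CE(\ft)$ for Chevalley--Eilenberg chains. Tamarkin's formality of the little disks \cite{T03} is a zigzag
\begin{multline}\label{eq:zigzag}
\Ch(F)\to\Ch(\Pi F)\leftarrow\Ch(\PaB)\xrightarrow{\ \Phi\ }\Ch(\PaCD)\\
\to\mathrm{Bar}(\ft)\xrightarrow{\ v\ }\CE(\ft)\leftarrow\Ger,
\end{multline}
in which every arrow other than $\Phi$ is a quasi-isomorphism defined over $\QQ$. The last arrow is dual to the map sending the cochain $t_{ab}^\vee$ to $\alpha_{ab}$ and the other generators to zero.

We have reversed one of Tamarkin's arrows, as follows. Let $\MC_\bullet(\ft)$ be the simplicial set of flat polynomial connections on simplices. A flat connection is a map from Chevalley--Eilenberg cochains to forms, so integration gives a map
\[
\textstyle\int\colon\Ch(\MC_\bullet(\ft))\to\CE(\ft).
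\]
It is a morphism of operads by Fubini's theorem. Holonomy along edges is a weak equivalence from $\MC_\bullet(\ft)$ to the nerve of $\exp\ft$. It has a section $\sigma$ that is natural in the Lie algebra and preserves products \cite{Ge}. The composite $\int\circ\,\sigma$ is polynomial and preserves weights, so it extends to the completed bar complex. This extension is $v$.

The composite of $v$ with Tamarkin's map $\Ger\to\CE(\ft)\to\mathrm{Bar}(\ft)$ is the standard inclusion, as one checks on the product and the bracket. Hence $v$ is a quasi-isomorphism, and \eqref{eq:zigzag} is homotopic to Tamarkin's zigzag.

\section{The method of images}

\subsection{Doubling}
Let $P$ be an operad in spaces, groupoids or complexes. Its \emph{double} $\DD P$ is the two-coloured operad with closed part $P(k)\otimes P(k)$ and open part $P(2n+m)$. In the open part, an aerial input $i$ labels two inputs $i$ and $\bar\imath$ of $P$. A closed operation $x\otimes y$ is inserted at $i$ by inserting $x$ at $i$ and $y$ at $\bar\imath$. The functor $\DD$ preserves quasi-isomorphisms and homotopies.

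Adding the mirror images of the aerial points defines maps
\[
F(k)\to F(k)\times F(k),\quad z\mapsto(z,\bar z),\qquad\text{and}\qquad\Cbar_{n,m}\to F(2n+m).
\]
They form a morphism of two-coloured operads with target $\DD F$. Choose singular fundamental chains, inductively on the dimension and compatibly with the faces. This gives a canonical class in $[\OC,\Ch(\DD F)]$, and the latter set equals $[\OC,\DD\Ch(F)]$ by the Eilenberg--Zilber theorem. Applying $\DD$ to \eqref{eq:zigzag}, we obtain for every $\Phi\in\Assoc(R)$ a class
\[
\mathbf w(\Phi)\in[\OC,\DD\Ger\otimes R],
\]
natural in $R$.

\subsection{Propagators}
For a ground vertex $j$, put $\bar\jmath=j$. On the duals of the open parts, consider the algebra map
\begin{align*}
(i\to j)&\mapsto t(e_{ij}-e_{\bar\imath j})+(1-t)(e_{i\bar\jmath}-e_{\bar\imath\bar\jmath})\qquad(i\ne j),\\
(i\to i)&\mapsto(1-2t)e_{i\bar\imath}.
\end{align*}
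On the duals of the closed parts, send loops to zero and set
\[
(i\to j)\mapsto t\,e_{ij}\otimes1-(1-t)\,1\otimes e_{ij}.
\]

\begin{lemma}
These maps are dual to an operad morphism $\kappa^t\colon\DD\Gra\to\KGra^\lp$.
\end{lemma}

\begin{proof}
It suffices to check cocompositions on generators. Suppose that $S$ collapses to an aerial vertex and that $i\neq j$ lie in $S$. The image of $(i\to j)$ becomes
\[
t\,e_{ij}\otimes1-(1-t)\,1\otimes e_{ij}+(1-2t)e_{*\bar*},
\]
which is the image of the inner edge plus the outer loop. If $S$ collapses to a ground vertex, then $i$ and $\bar\imath$ have the same image for $i\in S$, so edges leaving $S$ go to zero. The other cases are immediate.
\end{proof}

The image of a graph $\Gamma$ in $\Arn(N)$ is the form $\omega^t_\Gamma$, with $z_i$ and $\bar z_i$ regarded as independent variables. If $\Gamma$ has no loops, this form is pulled back from the quotient of configuration space by the complex affine group. That quotient has dimension $N-2$, so
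\begin{equation}\label{eq:dimension}
\omega^t_\Gamma=0\quad\text{if $\Gamma$ has no loops and more than $N-2$ edges.}
\end{equation}

\begin{lemma}\label{lem:indecomposable}
If $\Gamma$ has no loops and has $d$ edges, then $\omega^t_\Gamma$ vanishes on every nontrivial composition in $\DD\Ger$.
\end{lemma}

\begin{proof}
Under a collapse to a ground vertex, $\omega^t_\Gamma$ goes either to zero or to a product $\omega^t_{\Gamma_1}\otimes\omega^t_{\Gamma_2}$ for graphs without loops. Here $N_1+N_2=N+1$, so $d>(N_1-2)+(N_2-2)$. One of the factors therefore vanishes by \eqref{eq:dimension}.

Now collapse a set $S$ of $k\ge2$ aerial vertices containing $r$ edges. Write $\alpha_e$ and $\bar\alpha_e$ for the generators of the two inner copies of $\Arn(k)$, and put
\[
\theta_e=t\alpha_e-(1-t)\bar\alpha_e,\qquad\Theta=\prod_{e\subset S}\theta_e.
\]
Let $E$ and $\bar E$ be the odd derivations given by contraction with the two Euler vector fields, normalized by $E\alpha_e=\bar E\bar\alpha_e=1$. Since $(E-\bar E)\theta_e=1$, the cocomposition of $\omega^t_\Gamma$ is, up to sign,
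\[
\bigl(\Theta+(1-2t)\,\alpha_{*\bar*}\,(E-\bar E)\Theta\bigr)\,\omega^t_{\Gamma/S},
\]
where $\Gamma/S$ has $d-r$ edges and no loops. By \eqref{eq:dimension}, the last factor vanishes unless $d-r\le d-(2k-2)$, that is, unless $r\ge2k-2$. But the $\theta_e$ are forms on a variety of dimension $2k-2$, and they are all annihilated by the nonzero vector field corresponding to $(1-t)E+t\bar E$. So $\Theta=0$ when $r\ge2k-2$.
\end{proof}

\subsection{The weights}
\begin{definition}
Let $w$ represent $\mathbf w(\Phi)$. For a graph $\Gamma$ with $d$ edges and no loops, we set
\[
W_\Gamma(\Phi,t)=\langle\omega^t_\Gamma,\,w[\Cbar_{n,m}]\rangle .
\]
\end{definition}

Since $\DD\Ger$ has zero differential, a gauge transformation changes $w$ by a sum of compositions. By Lemma~\ref{lem:indecomposable}, $W_\Gamma$ is therefore independent of the representative. Taking for $\Phi$ the universal associator, we obtain $W_\Gamma\in\mathcal O(\Assoc)[t]$. Part (3) of Theorem~\ref{thm:main} is clear from the definition.

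\begin{proposition}\label{prop:formality}
Suppose that the closed part of $\kappa^t(w)$ is the Schouten bracket. Then the $W_\Gamma(\Phi,t)$ are the weights of a stable formality morphism. The hypothesis always holds for $t=1$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:loops}, $\tau\kappa^t(w)$ is an operad morphism, and its weights are the $W_\Gamma$. For $n=0$ there are no edges, so only the generator of dimension zero contributes, and it gives the product.

Let $W_m$ be the weight of the corolla with $m$ edges. Then $W_0=1$. Consider the graph with two aerial and $m-1$ ground vertices in which the first aerial vertex has an edge to each of the other vertices, and there are no further edges. Its coefficient in the Maurer--Cartan equation has two kinds of terms. Either the aerial vertices collide, or the second one lands on the real line in one of $m$ positions. This gives $W_{m-1}=mW_0W_m$, the usual relation for the Hochschild--Kostant--Rosenberg map. Hence $W_m=1/m!$.

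Finally, $w[F(2)]$ pairs to $1$ with $\alpha_{12}$ and to $-1$ with $\bar\alpha_{12}$. So the binary closed operation is the Schouten bracket for every $t$. For $t=1$ the closed part factors through a single copy of $\Ger(k)$, which vanishes in degree $2k-3$ when $k\ge3$.
\end{proof}

\begin{remark}
Write a polyvector field as a function $X(x,\xi)$ with odd variables $\xi$, and expand $X(x,\xi-\bar\xi)=\sum X'(x,\xi)X''(\bar\xi)$. Then $U^{\Phi,1}(X_1,\dots,X_n)(f_1,\dots,f_m)$ is obtained by evaluating a single Gerstenhaber word on $X_1',X_1'',\dots,X_n',X_n'',f_1,\dots,f_m$ and discarding the terms that contain a divergence.
\end{remark}

\section{Flat connections and regularized integrals}

In this section we work over $\CC$, and we prove parts (1) and (2) of Theorem~\ref{thm:main}.

\subsection{Compatible systems}
A \emph{compatible system} $A$ is a family of flat $\ft(k)$-valued connection forms $A_k$ on the spaces $F(k)$, subject to two conditions. The forms are equivariant for permutations, and on the face $F(k/S)\times F(S)$ the form $A_k$ restricts to the image of $A_{k/S}+A_S$. The holonomy of such a system is an operad morphism $\Pi F\to\exp\ft$. Pulling back along the doubling maps and integrating over fundamental classes gives, by Stokes' formula, a morphism
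\[
w_A\colon\OC\to\DD\CE(\ft).
\]
Let $T=\sum_{a<b}t_{ab}$, which is central in $\ft(k)$.

\begin{lemma}\label{lem:smooth}
Every $\Phi\in\Assoc(\CC)$ is the holonomy on $\PaB$ of a smooth compatible system $A$ with the following properties:
\begin{enumerate}
\item the coefficient of $t_{ab}$ in $A_k$ is $\dd\arg(z_a-z_b)/2\pi$;
\item the contraction of $A_k$ with the generator of rotations is $T/2\pi$.
\end{enumerate}
Moreover, $w_A$ represents $\mathbf w(\Phi)$.
\end{lemma}

\begin{proof}
The associator defines flat principal $\exp\ft(k)$-bundles on the $F(k)$. They are trivialized at the base points, and compatible with permutations and compositions. A full rotation has central holonomy $\exp T$. So parallel transport along rotations, corrected by the appropriate power of $\exp T$, lifts the circle action to these bundles.

It suffices to construct compatible smooth sections that are invariant under permutations and rotations. Modulo commutators, we take the sections defined by the angle functions. This settles the case $k=2$. For $k\ge3$ the section is prescribed on the boundary by induction, and the boundary contains the base points. Extending it from weight at most $p$ to weight at most $p+1$ amounts to extending a section of an affine bundle. This can be done with a partition of unity, followed by averaging.

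For the last assertion, let $\MC^\infty_\bullet(\ft)$ be defined like $\MC_\bullet(\ft)$, but with smooth forms. There are two operad morphisms from the smooth singular complex of $F$ to $\MC^\infty_\bullet(\ft)$. The first pulls back $A$ to each simplex, and the second is holonomy followed by $\sigma$. After integration, the first gives $w_A$ and the second gives $\mathbf w(\Phi)$. They become equal after composing with the weak equivalence from $\MC^\infty_\bullet(\ft)$ to the nerve of $\exp\ft$, so they define the same gauge class.
\end{proof}

\subsection{The vanishing lemma}
\begin{proposition}\label{prop:vanishing}
For every $\Phi\in\Assoc(\CC)$, the class $\mathbf w(\Phi)$ has a representative $w$ such that the closed part of $\kappa^t(w)$ is the Schouten bracket for all $t$.
\end{proposition}

\begin{proof}
Put $\lambda_e=\alpha_e+\bar\alpha_e$ and $\phi_e=\alpha_e-\bar\alpha_e$, and use the same names for the corresponding cochains on $\ft(k)\times\ft(k)$. Adjoin variables $u_e$ of degree zero with $\dd u_e=\lambda_e$, which behave like the $\alpha_e$ under cocomposition. We obtain a quasi-isomorphism of cooperads
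\begin{equation}\label{eq:adjoin}
\CE^\bullet(\ft\times\ft)[u]\longrightarrow(\Arn\otimes\Arn)[u].
\end{equation}
Let $\iota$ be contraction with $(T,-T)$ on the left and $E-\bar E$ on the right. It annihilates $u_e$ and $\lambda_e$, and $\iota\phi_e=2$. It anticommutes with $\dd$ and is a coderivation of both cooperads. For a fixed pair $e$, each side of \eqref{eq:adjoin} splits as a complex into $\operatorname{im}\iota\oplus\phi_e\operatorname{im}\iota$. Therefore \eqref{eq:adjoin} remains a quasi-isomorphism modulo $\operatorname{im}\iota$.

Take $A$ as in Lemma~\ref{lem:smooth}. By property (1), the doubled connection on $F(k)$ sends $\lambda_e$ to zero, so we may extend it by $u_e\mapsto0$. By property (2), it intertwines $\iota$ with a multiple of the contraction with the rotation vector field. Hence integration over $F(k)$ annihilates $\operatorname{im}\iota$.

It follows that the closed part of $w_A$ is gauge equivalent to the restriction of a Maurer--Cartan element $c$ formed by functionals on $(\Arn\otimes\Arn)[u]$ that vanish on $\operatorname{im}\iota$. Closed gauge transformations act on the whole morphism, so we may choose $w$ with this closed part.

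Call a polynomial in the $u_e$ and $\lambda_e$ \emph{pure}. Pure elements lie in $\ker\iota=\operatorname{im}\iota$, so $c$ annihilates them. Consider an element
\[
\phi_{e_0}\lambda_{e_1}\cdots\lambda_{e_r}=\pm\dd\bigl(u_{e_1}\phi_{e_0}\lambda_{e_2}\cdots\lambda_{e_r}\bigr),\qquad r\ge1.
\]
In every cocomposition of the primitive, one of the two factors is pure. The Maurer--Cartan equation then shows that $c$ annihilates this element too.

Now take $2k-3$ edges on $k\ge3$ vertices. Since $\Arn(k)$ vanishes above degree $k-1$, we have $\prod\lambda_e=X+Y$, where $X$ has bidegree $(k-1,k-2)$ and $Y$ has bidegree $(k-2,k-1)$. Replacing one factor $\lambda_e$ by $\phi_e$ in all possible ways and summing gives $X-Y$. Thus $c$ annihilates both $X+Y$ and $X-Y$. It therefore annihilates
\[
\prod\theta_e=t^{k-1}(t-1)^{k-2}X+t^{k-2}(t-1)^{k-1}Y,
\]
and all closed operations of arity at least three in $\kappa^t(w)$ vanish.
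\end{proof}

By Propositions~\ref{prop:formality} and~\ref{prop:vanishing}, the formality relations hold at every complex point of $\Assoc\times\mathbb A^1$. Since $\mathcal O(\Assoc)$ is a polynomial ring, they hold identically. This proves part (1) of Theorem~\ref{thm:main}.

\subsection{The Knizhnik--Zamolodchikov system}
We use the following results of \cite[\S\S6--7]{DPP}. On a manifold with corners, forms with logarithmic singularities compute singular cohomology. Once a regularization is chosen, these forms have regularized restrictions to the faces and regularized integrals, which satisfy the formulae of Stokes and Fubini. The regularized integral is the ordinary one whenever the latter converges absolutely.

We first choose the regularization. For each $k$, let $\rho_k$ be a positive function of $k$ points in $\CC$ that is homogeneous of degree one and invariant under translations, permutations and conjugation. We require its ratio to $(\sum|z_a-z_b|^2)^{1/2}$ to be smooth and positive on $F(k)$. Start with $\rho_2=|z_1-z_2|$. By extending inductively from the boundary, we can arrange that $\rho_k=\rho_{k/S}$ on the face where $S$ collapses.

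Write $\rho_S$ for the value on the subconfiguration $S$, and put $r_S=\rho_S/\rho_k$. Consider a corner where a nested family $\mathcal N$ of subsets collapses. For $S\in\mathcal N$, the function $r_S$ is a positive smooth multiple of the product of the boundary coordinates of those $S'\in\mathcal N$ that contain $S$. Hence there is a unique scale on this corner that sends $r_S$ to $1$ for all $S\in\mathcal N$. These scales form a regularization of $F(k)$, which is degenerate in general.

On the face $F(k/S)\times F(S)$, the function $r_{S'}$ restricts to $\rho_{S'}/\rho_S$ if $S'\subset S$, and to the corresponding function on $F(k/S)$ otherwise. So the induced regularization of the face is the product one. The same prescription regularizes $\Cbar_{n,m}$. It is compatible with doubling because $\rho_S=\rho_{\bar S}$.

\begin{proposition}
We have $W_\Gamma(\Phi_\KZ,t)=I_\Gamma(t)$.
\end{proposition}

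\begin{proof}
Consider the logarithmic connections
\[
A^\KZ_k=\frac1{2\pi\iu}\sum_{a<b}t_{ab}\,\dd\log\frac{z_a-z_b}{\rho_k}.
\]
Their coefficients satisfy the Arnold relations, because these relations only involve differences of the generators. So the connections are flat, and they form a compatible system for regularized restriction. Regularized integration gives a morphism $w^\KZ\colon\OC\to\DD\CE(\ft)$, which takes values in $\DD\Ger$. Since $I_\Gamma(t)$ converges absolutely \cite{ARTW}, we have
\[
\langle\omega^t_\Gamma,w^\KZ[\Cbar_{n,m}]\rangle=I_\Gamma(t).
\]

It remains to show that $w^\KZ$ represents $\mathbf w(\Phi_\KZ)$. The regularized holonomy of the half twist is $\exp(t_{12}/2)$. At both ends of the interval of real configurations $z_1<z_2<z_3$ we have $\rho_3=|z_1-z_3|$, and the scale is the standard unit tangent vector. So the holonomy along this interval is $\Phi_\KZ$.

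Let $A$ be a smooth system with the same holonomy, given by Lemma~\ref{lem:smooth}. We solve for a gauge transformation $g_k$ from $A^\KZ_k$ to $A_k$ on the universal cover of $F(k)$, one weight at a time. Each step requires a primitive of a closed logarithmic one-form, which exists by the logarithmic de Rham theorem. Since the holonomies agree, $g_k$ descends to $F(k)$ and can be normalized to have regularized value $1$ at all base points. It is then unique. By uniqueness, the $g_k$ are equivariant and compatible with restriction to faces.

Gauge transforming $A^\KZ_k$ by $\exp(s\log g_k)$ gives a compatible system of flat logarithmic connections on $F(k)\times[0,1]$, polynomial in $s$ in each weight. Its regularized integral is a homotopy from $w^\KZ$ to $w_A$.
\end{proof}

\section{The weight drop}

For a dg operad $P$, let $B(P)$ be the component of the bar construction of $\DD P$ with $n$ closed inputs, $m$ open inputs and open output. It is spanned by rooted trees whose vertices are decorated by operations of $\DD P$. The degree of a tree is the degree of its decorations plus its number of internal edges, and the differential includes the contraction of edges.

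The faces of $\Cbar_{n,m}$ are indexed by such trees. Given $w\colon\OC\to\DD P$, decorate the tree of each face by the images of the fundamental classes of its factors, and sum over all faces. The result is a cycle $z(w)\in B(P)$ of degree $d$. Its homology class is natural in $P$ and depends only on the gauge class of $w$.

Put $H=H_d(B(\Ger))$. This finite-dimensional space is graded by the \emph{weight} $p$, meaning the total number of brackets. Its part of weight $p$ is represented by trees with $d-p$ internal edges. By Lemma~\ref{lem:indecomposable}, $\omega^t_\Gamma$ defines a cocycle supported on trees with one vertex. It gives a functional on the part of $H$ of weight $d$, and
\begin{equation}\label{eq:pairing}
W_\Gamma(\Phi,t)=\langle\omega^t_\Gamma,z(\mathbf w(\Phi))\rangle.
\end{equation}

\begin{proposition}\label{prop:drop}
The space $H$ is concentrated in weights $p$ with $d-q(n,m)\le p\le d$.
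\end{proposition}

\begin{proof}
Call a vertex \emph{unary} if it has an open output and its only input is closed. Such a vertex is decorated by $\Ger(2)$, and it records an aerial point or cluster meeting its image. All other vertices have at least two inputs.

Filter $B(\Ger)$ by the number of open vertices that are not unary, plus twice the number of closed vertices. Contracting the edge from a unary vertex to its parent preserves this number, and every other contraction lowers it.

Fix the tree obtained by erasing the unary vertices other than the root. The corresponding summand of the associated graded complex is a tensor product over the remaining vertices. A non-unary open vertex with $a$ closed and $b$ open inputs contributes the cube
\[
\bigoplus_{J\subset\{1,\dots,a\}}\Ger(2a+b-|J|)\otimes\Ger(2)^{\otimes J},
\]
where $J$ is the set of inputs that pass through a unary vertex.

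The maps of the dual cube are the cocompositions $\Delta_i$ that collapse a pair $\{i,\bar\imath\}$. Each $\Delta_i$ has a right inverse $s_i$. It is the algebra map that identifies the collapsed point with $i$ and sends the inner generator to $\alpha_{i\bar\imath}$. Checking on generators, we see that $s_j$ commutes with $\Delta_i$ for $i\ne j$. In particular, the $s_j$ with $j\neq i$ preserve the kernel of $\Delta_i$. By induction on $a$, the cube has homology only at $J=\varnothing$.

Hence the homology of $B(\Ger)$ is a subquotient of the span of the trees with no unary vertex except possibly the root. A tree with $n+m$ leaves, all of whose vertices have at least two inputs, has at most $n+m-2$ internal edges. A unary root adds one edge, and it can only occur when $m=0$. Thus $d-p\le q(n,m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part (4)]
The last three arrows of \eqref{eq:zigzag} identify $H$ with $H_d(B(\Ch(\PaCD)))$, compatibly with weights. So $H$ is an algebraic representation of $\GRT_1$, compatible with the gradings, and
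\[
z(\mathbf w(g\cdot\Phi))=g\cdot z(\mathbf w(\Phi))\qquad(g\in\GRT_1).
\]
Fix a rational associator $\Phi_0$. By \eqref{eq:pairing}, the function $g\mapsto W_\Gamma(g\cdot\Phi_0,t)$ is a sum of matrix coefficients from weight $p$ to weight $d$. Such a coefficient is homogeneous of degree $d-p$, which is at most $q(n,m)$ by Proposition~\ref{prop:drop}. The isomorphism $g\mapsto g\cdot\Phi_0$ is triangular with respect to word length, so it identifies the degree filtrations on $\GRT_1$ and $\Assoc$.
\end{proof}

\section{Equivariance}

In this section $t=1$, and we omit it from the notation.

\subsection{The graph complex}
Let $\GC_2$ be Kontsevich's graph complex. Let $\Graphs$ be the operad of graphs with external vertices and at least trivalent internal vertices. The inclusion $\Ger\to\Graphs$ is a quasi-isomorphism. Discarding the graphs with internal vertices gives an operad morphism $\pi\colon\Graphs\to\Gra$, which extends the inclusion of $\Ger$.

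For a cocycle $\gamma\in\GC_2$ of degree zero, let $\gamma_k\in\Graphs(k)$ be the sum over all ways of making $k$ of its vertices external. The cocycle acts on $\Graphs$ by a derivation $D_\gamma$, which is the commutator with $\gamma_1$ plus the insertion of $\gamma$ at internal vertices. Every term of $D_\gamma$ has internal vertices, so $\pi D_\gamma=0$.

We use the following theorems.
\begin{enumerate}
\item[(W1)] For every $\psi\in\mathfrak{grt}_1$ there is a cocycle $\gamma_\psi$ of degree zero such that the action of $\psi$ on $\Ch(\PaCD)$ and the derivation $D_{\gamma_\psi}$ define the same homotopy derivation of $\Ger$. The map $\psi\mapsto[\gamma_\psi]$ is an isomorphism onto $H^0(\GC_2)$ \cite{Wil}.
\item[(W2)] $H^{-1}(\GC_2)=0$ \cite{Wil}.
\item[(D)] The group $\exp H^0(\GC_2)$ acts simply transitively, by precomposition, on homotopy classes of stable formality morphisms. This is \cite[Theorem 6.2]{Dol}, together with the comparison of graph complexes in \cite{Wil}.
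\end{enumerate}

Let $\mathfrak c$ be the closed part of the convolution Lie algebra with values in $\Graphs$, with the differential $\delta$ twisted by the bracket. Write $\widehat\gamma=(\gamma_k)_{k\ge2}\in\mathfrak c^0$. The cocycle equation for $\gamma$, with some vertices made external, reads
\begin{equation}\label{eq:hat}
D_\gamma(\text{bracket})=\pm\delta\widehat\gamma.
\end{equation}
Note that $\pi(\widehat\gamma)=\gamma$. Note also that $H^0(\mathfrak c)=0$. Indeed, we may replace $\Graphs$ by $\Ger$, and then an element of degree zero would lie in degree $2k-2$ of $\Ger(k)$, which vanishes for $k\ge2$.

\subsection{The variation of the weights}
\begin{proposition}\label{prop:variation}
Let $\Phi_s=\exp(s\psi)\cdot\Phi$ and $U_s=U^{\Phi_s}$. There is an open element $\eta_s$ of degree zero, supported on $n\ge1$ and polynomial in $s$ in each arity, such that
\[
\frac{\dd U_s}{\dd s}=\pm\,U_s\circ\gamma_\psi+\dd_{U_s}\eta_s.
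\]
The sign depends only on the conventions for the two actions.
\end{proposition}

\begin{proof}
We work with coefficients that are polynomial in $s$. Put $\gamma=\gamma_\psi$, and choose a representative $w$ of $\mathbf w(\Phi_s)$. Let $\epsilon^2=0$. By (W1), the morphism $(1+\epsilon D_\gamma)w\colon\OC\to\DD\Graphs$ represents $\mathbf w(\Phi_{s+\epsilon})$.

The inclusion $\fg(\DD\Ger)\to\fg(\DD\Graphs)$ remains a quasi-isomorphism after twisting by $w$. We can therefore write
\begin{equation}\label{eq:w'}
D_\gamma w=w'+\dd_wh,
\end{equation}
where $w'$ takes values in $\DD\Ger$ and $h$ has degree zero. Then $w+\epsilon w'$ also represents $\mathbf w(\Phi_{s+\epsilon})$, so that $\dd U_s/\dd s=\tau\kappa(w')$.

We next determine the closed part of $h$. For $t=1$, the closed part of $\kappa\pi$ factors through the map $\Graphs\otimes\Graphs\to\Graphs$ that retains only the edgeless graph in the second factor. Let $h_c$ and $w'_c$ in $\mathfrak c$ be the images of $h$ and $w'$ under this map. Equation \eqref{eq:w'} gives
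\[
D_\gamma(\text{bracket})=w'_c+\delta h_c.
\]
For degree reasons, $w'_c$ is a multiple of the bracket. In arity two, the other two terms only involve graphs with internal vertices, so $w'_c=0$. By \eqref{eq:hat} and the vanishing of $H^0(\mathfrak c)$, the element $h_c$ differs from $\pm\widehat\gamma$ by a coboundary. After changing $h$ by a $\dd_w$-coboundary, we may assume that $h_c=\pm\widehat\gamma$.

Thus $\kappa\pi(h)=\pm\gamma+\eta$, where $\eta$ is open. The components of $\eta$ with $n=0$ vanish, since they would need edges. Put $U^\lp=\kappa(w)$ and apply $\kappa\pi$ to \eqref{eq:w'}. Since $\pi D_\gamma=0$, we obtain
\begin{equation}\label{eq:with-loops}
\kappa(w')=\pm\,U^\lp\circ\gamma-\dd_{U^\lp}\eta.
\end{equation}

It remains to remove the loops. By Lemma~\ref{lem:loops}, $\tau\dd_{U^\lp}\eta=\dd_{U_s}\tau\eta$. When $\gamma$ is inserted at a vertex with a loop, the loop can become a new edge of $\gamma$. Hence
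\[
\tau(U^\lp\circ\gamma)=U_s\circ\gamma\pm V(\nabla\gamma).
\]
Here $\nabla$ adds one edge in all possible ways. The element $V(\beta)$ is formed from the graphs of $U^\lp$ with exactly one loop, by deleting the loop and inserting $\beta$ at its vertex.

Consider the part of the Maurer--Cartan equation for $U^\lp$ with exactly one loop. As in Lemma~\ref{lem:loops}, inserting the bracket never removes a loop, so graphs with two loops do not contribute. The equation therefore says that the one-loop part of $U^\lp$, with the looped vertex as a distinguished input, is a morphism of $L_\infty$-modules from the adjoint module to the module defined by $U_s$. Equivalently, $V(\dd\beta)=\pm\dd_{U_s}V(\beta)$ for every $\beta$ in the graph complex.

The operator $\nabla$ anticommutes with the differential of $\GC_2$ \cite{KWZ}, so $\nabla\gamma$ is a cocycle of degree $-1$. It is exact by (W2), and hence $V(\nabla\gamma)$ is $\dd_{U_s}$-exact. Applying $\tau$ to \eqref{eq:with-loops} now gives the result.
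\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsor}]
By Proposition~\ref{prop:variation}, the family $U_s\circ\exp(\mp s\gamma_\psi)$ is a homotopy. Therefore $U^{\exp(\psi)\cdot\Phi}$ is homotopic to $U^\Phi\circ\exp(\pm\gamma_\psi)$, which is the asserted equivariance. The map $\psi\mapsto\exp(\psi)\cdot\Phi$ is a bijection onto the set of associators. Bijectivity now follows from (W1) and (D).
\end{proof}

\begin{corollary}
The weights of $U^{\Phi,1}$ generate the same field as the coefficients of $\Phi$. No homotopic stable formality morphism is defined over a smaller field.
\end{corollary}

\begin{proof}
Suppose that $U$ is homotopic to $U^{\Phi,1}$ and is defined over a subfield $K$. By Theorem~\ref{thm:torsor} over $K$, it is homotopic to $U^{\Phi',1}$ for some $\Phi'\in\Assoc(K)$. By injectivity over the larger field, $\Phi'=\Phi$. Conversely, the weights of $U^{\Phi,1}$ are rational polynomials in the coefficients of $\Phi$.
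\end{proof}

\section{Motivic weights}

Let $\mathcal P$ be the ring of motivic periods of mixed Tate motives over $\mathbb Z$, and let $\mathcal U$ be the unipotent radical of their de Rham Galois group. We recall two facts from \cite{DG,Br}.

First, the motivic fundamental groupoid of $\mathbb P^1\setminus\{0,1,\infty\}$ gives an associator $\Phi^\mot\in\Assoc(\mathcal P)$ with period $\Phi_\KZ$. Its coefficients of word length $j$ are motivic multiple zeta values of weight $j$, divided by $\LL^j$.

Second, for a field $K$ of characteristic zero, the homomorphisms $\chi\colon\mathcal P\to K$ with $\chi(\LL)=1$ form a torsor under $\mathcal U(K)$. The map $\chi\mapsto\chi(\Phi^\mot)$ is equivariant for a homomorphism $\mathcal U\to\GRT_1$, which is injective by Brown's theorem. For $K=\CC$, the period map, rescaled so that $\LL\mapsto1$, is such a homomorphism $\chi$, and it sends $\Phi^\mot$ to $\Phi_\KZ$.

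\begin{definition}
The \emph{motivic weight} of $\Gamma$ is $W^\mot_\Gamma=W_\Gamma(\Phi^\mot,t)\in\mathcal P[t]$. The \emph{Galois conjugates} of Kontsevich's formula are the families $\bigl(\chi(W^\mot_\Gamma)\bigr)_\Gamma$, for $\chi$ as above.
\end{definition}

\begin{proof}[Proof of Corollary~\ref{cor:motivic}]
Part (1) follows from parts (2) and (4) of Theorem~\ref{thm:main}, since products of motivic multiple zeta values are linear combinations of motivic multiple zeta values of the same total weight. Part (2) is part (1) of that theorem, applied with $R=\mathcal P[t]$. The conjugate defined by $\chi$ is $U^{\chi(\Phi^\mot),t}$, so part (3) follows from Theorem~\ref{thm:torsor} and Brown's theorem.
\end{proof}

The Deligne--Drinfeld conjecture \cite{OAI}, combined with Brown's theorem, says that $\mathcal U\to\GRT_1$ is an isomorphism. In that case every associator has the form $\chi(\Phi^\mot)$, and Theorem~\ref{thm:torsor} shows that each homotopy class contains exactly one Galois conjugate of the logarithmic formula.

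\begin{remark}
Restricting the graded representation $H$ to the motivic Galois group makes it the de Rham realization of a mixed Tate motive over $\mathbb Z$. By \eqref{eq:pairing}, all the motivic weights of type $(n,m)$ are, up to a Tate twist, matrix coefficients of this one motive. Proposition~\ref{prop:drop} says that it has at most $q(n,m)+1$ nonzero weight-graded pieces, in consecutive Tate degrees. This is the geometric reason for the weight drop.
\end{remark}

\end{document}
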